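\documentclass[a4paper,12pt]{amsart}
\usepackage{amsthm, amssymb, amsmath}
\usepackage{tikz}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nt}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ad}{ad}

\title[Isomorphism of hyperbolic-by-abelian groups]{The isomorphism problem for (one-ended~hyperbolic)-by-abelian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give an algorithm that decides isomorphism between mapping tori of automorphisms of one-ended hyperbolic groups, and more generally between groups that are virtually (one-ended hyperbolic)-by-abelian. Torsion is allowed, and isomorphisms need not preserve the fibres. We first show that these groups have a canonical decomposition resembling that of a $3$-manifold. Boundedness of Euler classes then leaves finitely many relevant ways to match the pieces modulo their abelian normal subgroups, and what remains is an orbit problem for $\GL_d(\Z)$. The algorithm also applies to central extensions of non-elementary hyperbolic groups and to the admissible groups of Croke and Kleiner.
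\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The purpose of this paper is to solve the isomorphism problem for the groups $G\rtimes_\phi\Z$, where $G$ is a one-ended hyperbolic group. The proof allows any finitely generated abelian group in place of $\Z$.

\begin{thm}\label{thm:main}
Consider the class of groups that have a finite index subgroup $M$ fitting in an exact sequence
\[
1\longrightarrow G\longrightarrow M\longrightarrow Q\longrightarrow 1,
\]
with $G$ one-ended hyperbolic and $Q$ finitely generated abelian. There is an algorithm that, given finite presentations of two groups in this class, decides whether they are isomorphic.
\end{thm}

The input consists of the two presentations only. The fibre $G$ is in general not unique, and an isomorphism is not asked to respect it. We assume neither that $G$ is virtually torsion-free nor that it is residually finite.

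Some cases were known. The isomorphism problem was solved for hyperbolic groups by Sela \cite{Sela}, Dahmani and Groves \cite{DGr}, and Dahmani and Guirardel \cite{DG11}. It was solved for torsion-free relatively hyperbolic groups with abelian or nilpotent parabolic subgroups in \cite{DGr, DT19}. When $G$ is a surface group and $Q=\Z$, it is a part of the homeomorphism problem for Haken $3$-manifolds, see Hemion \cite{Hem}. For $G$ torsion-free and $Q=\Z$, Martino \cite{Mar} recently solved the conjugacy problem in $M$. To our knowledge, the isomorphism problem was open even in that setting. We do not treat general fibres with infinitely many ends. For free fibres the question is tied to the conjugacy problem in $\Out(F_n)$, see \cite{JKS}.

We will prove that a group $M$ as in Theorem \ref{thm:main} acts on a tree whose vertices are of two kinds, \emph{tori} and \emph{blocks}. The stabiliser of a torus is virtually abelian. The stabiliser $M_v$ of a block has a free abelian normal subgroup $N_v$, and $M_v/N_v$ is either hyperbolic, or virtually the group of a cusped hyperbolic $3$-manifold. We call such groups \emph{admissible} (Definition \ref{def:adm}). Two admissible groups are compared through the following data.

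\begin{itemize}
\item The tree, which does not depend on a choice of fibre (Proposition \ref{prop:canonical}) and is computable (Proposition \ref{prop:compute});
\item the groups $M_v/N_v$, with their peripheral subgroups;
\item the classes of the extensions $N_v\to M_v\to M_v/N_v$, relative to the peripheral subgroups (Proposition \ref{prop:list});
\item the positions of the lattices $N_v$ inside the stabilisers of tori (Section \ref{sec:glue}).
\end{itemize}

\begin{ex}\label{ex:twist}
Suppose that $G=A*_{\langle c\rangle}B$, with $A,B$ non-elementary and $\langle c\rangle$ malnormal in both. Let $\phi$ be the identity on $A$ and conjugation by $c$ on $B$. Then
\[
G\rtimes_\phi\langle t\rangle=(A\times\langle t\rangle)*_{\langle c,t\rangle}(B\times\langle c^{-1}t\rangle).
\]
There are two orbits of blocks and one orbit of tori. This group is not hyperbolic relative to proper subgroups, so the algorithms for relatively hyperbolic groups say nothing about it. If $\eta:A\to\Z$ is non-zero and kills $c$, then $a\mapsto at^{\eta(a)}$ extends to an automorphism that moves the fibre.
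\end{ex}

\begin{ex}\label{ex:merge}
Amalgamate three groups $A_1,A_2,B$ along $\langle c\rangle$ in the same way, and twist only $B$. Now $t$ centralises both $A_1$ and $A_2$, and they lie in a single block $(A_1*_{\langle c\rangle}A_2)\times\langle t\rangle$. Thus the tree that we use may forget a part of the JSJ decomposition of the fibre, and $M_v/N_v$ may have many automorphisms.
\end{ex}

\begin{ex}\label{ex:pA}
Cut a closed orientable surface $\Sigma$ along an essential separating curve, and choose on each side a pseudo-Anosov class, represented by a homeomorphism fixing the curve pointwise. The two homeomorphisms commute, and define a $\Sigma$-bundle over the $2$-torus. Its group has two orbits of blocks, each the product of $\Z$ with the group of a cusped $3$-manifold. They are glued along $\Z^3$.
\end{ex}

Theorem \ref{thm:main} is a case of the following.

\begin{thm}\label{thm:adm}
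The isomorphism problem is decidable among admissible groups.
\end{thm}

\begin{cor}\label{cor:others}
The isomorphism problem is decidable in the union of the following classes.
\begin{enumerate}
\item Extensions $1\to A\to M\to H\to 1$, where $A$ is finitely generated abelian, and $H$ is a non-elementary hyperbolic group that acts on $A$ through a finite group. This includes central extensions.
\item The admissible groups of Croke and Kleiner \cite{CK}.
\item Fundamental groups of bundles over closed flat manifolds whose fibre is a closed hyperbolic surface. In particular, homotopy equivalence of such bundles is decidable.
\end{enumerate}
\end{cor}

Two infinite families of choices have to be controlled. First, the outer automorphism group of $M_v/N_v$ may be as large as a mapping class group, and its elements need not lift to $M_v$. We use bounded cohomology to show that a finite index subgroup does lift, and does so without disturbing the edge groups. Second, once $N_v$ has rank at least $2$, there are infinitely many ways to match it with its counterpart. The gluing conditions are linear, but invertibility is not. We turn invertibility into an orbit problem, by comparing the homomorphisms from one group to the other with the endomorphisms of the first. The steps are summarised in Figure \ref{fig:algo}.

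\begin{figure}[htb]
\centering
\begin{tikzpicture}[box/.style={rectangle, rounded corners, draw, align=center, font=\small}, node distance=1.9cm]
\node (a) [box] {Find an admissible graph of groups\\ for each input (Prop.~\ref{prop:compute})};
\node (b) [box, below of=a] {List the relevant isomorphisms between\\ the quotients $M_v/N_v$ (Prop.~\ref{prop:list})};
\node (c) [box, below of=b] {For each choice, compute by linear algebra\\ all the homomorphisms that lift it (Lemma~\ref{lem:linear})};
\node (d) [box, below of=c] {Decide whether one of the lifts is invertible\\ (Lemmas~\ref{lem:torsor} and \ref{lem:orbit})};
\draw[->] (a) -- (b);
\draw[->] (b) -- (c);
\draw[->] (c) -- (d);
\end{tikzpicture}
\caption{The algorithm. The two groups are isomorphic exactly when the last step succeeds for at least one choice.}\label{fig:algo}
\end{figure}

The general plan is that of the classification of $3$-manifolds, and several of its ingredients have been used for other groups. Our admissible groups are modelled on those of \cite{CK}, on the extended admissible groups of Margolis and Nguyen \cite{MN}, and on the higher graph manifolds of Frigerio, Lafont and Sisto \cite{FLS}. Refining the JSJ decomposition of the fibre by a Nielsen--Thurston reduction system is the method of \cite{Mar}. Our merging of vertices is a variant of the tree of cylinders of Guirardel and Levitt \cite{GL11}. Dahmani and Touikan \cite{DT23} use linear systems to glue pieces of the form $F_n\times\Z$, for fibre-preserving isomorphisms between certain free-by-cyclic groups.

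In Section \ref{sec:trees} we define admissible trees, and prove that they are canonical and computable. In Section \ref{sec:fibres} we construct one for each group of Theorem \ref{thm:main}. Section \ref{sec:block} compares two blocks, and Section \ref{sec:glue} assembles these comparisons.

\section{Admissible trees and their computability}\label{sec:trees}

\subsection*{Notations}

\begin{nt}~
\begin{itemize}
\item Maps are composed from right to left, and $\ad(g)(x)=gxg^{-1}$.
\item $R^m$ is the subgroup generated by the $m$-th powers in a group $R$. It has finite index if $R$ is finitely generated and virtually abelian.
\item Two subgroups are \emph{commensurable} if their intersection has finite index in both.
\item If $M$ acts on a tree, $M_x$ is the stabiliser of the vertex or edge $x$. A subgroup is \emph{elliptic} if it fixes a vertex.
\item A \emph{cusped group} is the fundamental group of an orientable, non-compact, complete hyperbolic $3$-manifold of finite volume.
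\end{itemize}
\end{nt}

We use two standard facts on a cusped group $K$. Its centre is trivial. If it acts without inversions on a tree, with virtually abelian edge stabilisers and elliptic cusp subgroups, then it is elliptic. The second fact holds because the manifold is irreducible and its incompressible tori are peripheral.

\subsection*{Admissible trees}

\begin{defn}\label{def:adm}
Let $k\geq 0$. Let $M$ act cocompactly on a tree $T$, preserving a bipartition of the vertices into \emph{blocks} and \emph{tori}. The tree, which may be a single block, is \emph{$k$-admissible} if the following hold.
\begin{enumerate}
\item[(A1)] Each torus has finite valence, at least $2$, and its stabiliser is virtually $\Z^{k+1}$.
\item[(A2)] For each block $v$, the group $M_v$ has a free abelian normal subgroup $N_v$, and $v$ is of one of two types.
\begin{enumerate}
\item[(H)] $N_v$ has rank $k$, the group $M_v$ acts on it through a finite group, and $M_v/N_v$ is non-elementary hyperbolic.
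\item[(K)] $N_v$ has rank $k-1$, and $M_v$ has a finite index subgroup $N_v\times K$ with $K$ cusped. Every subgroup of $M_v$ isomorphic to $\Z^{k+1}$ virtually fixes an edge at $v$.
\end{enumerate}
\item[(A3)] $N_v$ fixes every edge at $v$. It has finite index in $M_e\cap M_{e'}$ whenever $e,e'$ are distinct edges at $v$.
\item[(A4)] If $v,w$ are distinct blocks of type (H) adjacent to the same torus, then $N_v$ and $N_w$ are not commensurable.
\end{enumerate}
A group is \emph{admissible} if it has a $k$-admissible tree for some $k$.
\end{defn}

By (A1), edge stabilisers are virtually $\Z^{k+1}$. The stabiliser of a block contains a non-abelian free group.

\begin{rem}\label{rem:radical}
In both types, $M_v/N_v$ has a largest finite normal subgroup, and no infinite virtually abelian normal subgroup. So $M_v$ has a largest virtually abelian normal subgroup $R_v$, in which $N_v$ has finite index. The conditions persist if $N_v$ is replaced by a finite index subgroup that is normal in $M_v$. In particular we may replace it by the characteristic subgroup $R_v^m$, for any multiple $m$ of $|R_v/N_v|$.
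\end{rem}

\begin{rem}\label{rem:relhyp}
Granted the other conditions, the last sentences of (K) and (A3) are together equivalent to the following: $M_v/N_v$ is hyperbolic relative to the groups $M_e/N_v$, where $e$ runs over representatives of the orbits of edges at $v$. Indeed, in type (H) they say that these two-ended groups form an almost malnormal family, and \cite[Theorem 7.11]{Bow12} applies. In type (K) they say that $e\mapsto M_e/N_v$ is a bijection from the edges at $v$ to the commensurators of the cusp subgroups of $K$. Conversely, peripheral subgroups always form an almost malnormal family, and contain a conjugate of every $\Z^2$.
\end{rem}

\subsection*{The tree is canonical}

\begin{lem}\label{lem:segments}
Let $T$ be a $k$-admissible tree for $M$.
\begin{enumerate}
\item A subgroup isomorphic to $\Z^{k+1}$ fixes no segment that has a block in its interior.
\item The fixed set of a subgroup isomorphic to $\Z^k$ has diameter at most $4$.
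\item Every subgroup isomorphic to $\Z^{k+1}$ is elliptic, and $k+1$ is the largest rank of a free abelian subgroup of $M$.
\end{enumerate}
\end{lem}

\begin{proof}
If a subgroup $B$ fixes two edges at a block $v$, it is virtually contained in $N_v$ by (A3). This proves (1). If $B\cong\Z^k$, it also shows that $v$ has type (H) and that $B$ is commensurable with $N_v$. The interior of a segment of length $5$ contains two blocks adjacent to one torus, so (2) follows from (A4).

A finitely generated free abelian group that is not elliptic acts by translations on a line. The kernel of this action has rank less than $k$ by (2), so the group has rank at most $k$. Free abelian subgroups of vertex stabilisers have rank at most $k+1$. This rank is attained in every block. In type (K), take the product of $N_v$ with a cusp subgroup. In type (H), adjoin to $N_v$ an element that centralises it and has infinite order modulo $N_v$.
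\end{proof}

\begin{prop}\label{prop:canonical}
Let $T$ be a $k$-admissible tree for $M$, let $T'$ be a $k'$-admissible tree for $M'$, and let $f:M\to M'$ be an isomorphism. Then $k=k'$, and there is a unique $f$-equivariant isomorphism $T\to T'$. It preserves tori, blocks, and the types of blocks.
\end{prop}

\begin{proof}
Identify $M$ with $M'$ by $f$. Lemma \ref{lem:segments}(3) gives $k=k'$. We first show that the stabiliser of each block $v$ of $T$ is elliptic in $T'$.

Suppose that $v$ has type (H). If $N_v$ were not elliptic in $T'$, it would have a unique invariant line. Then $M_v$ would preserve this line, and would be virtually polycyclic because edge stabilisers are virtually abelian. This is impossible. So the fixed set of $N_v$ in $T'$ is non-empty. It is $M_v$-invariant, and bounded by Lemma \ref{lem:segments}(2). Hence $M_v$ is elliptic.

Suppose that $v$ has type (K). The product of $N_v$ with any cusp subgroup of $K$ is elliptic in $T'$ by Lemma \ref{lem:segments}(3). Hence $K$ fixes a vertex of $T'$. This vertex is unique, since $K$ is not virtually abelian, so $N_v\times K$ fixes it. Therefore $M_v$ has a finite orbit, and is elliptic.

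In both cases $M_v$ fixes a unique vertex of $T'$, which is a block. By symmetry the two trees have the same block stabilisers, and in each tree distinct blocks have distinct stabilisers. The type of $v$ is determined by the rank of $R_v$.

It remains to recover the tori from the block stabilisers. Assign to a torus $u$ the commensurability class of $M_u$. By (A1), this class contains a copy of $\Z^{k+1}$ that fixes two distinct blocks. Conversely, if a copy of $\Z^{k+1}$ fixes two distinct blocks, then by Lemma \ref{lem:segments}(1) they are adjacent to one torus $u$, and the copy has finite index in $M_u$. The same lemma shows that distinct tori give distinct classes, and that $u$ is adjacent to $v$ if and only if $M_v$ contains a finite index subgroup of $M_u$. These descriptions are the same for $T$ and $T'$, which gives the isomorphism and its uniqueness.
\end{proof}

\begin{cor}\label{cor:comm}
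If $M_0$ has finite index in $M$, then $M$ is admissible if and only if $M_0$ is.
\end{cor}

\begin{proof}
An admissible tree for $M$ is admissible for $M_0$, with the subgroups $N_v\cap M_0$. For the converse we may therefore assume that $M_0$ is normal. Applying Proposition \ref{prop:canonical} to conjugations by elements of $M$, we extend the action of $M_0$ on its tree to $M$. Each old stabiliser is normal and of finite index in the new one. By Remark \ref{rem:radical} we may take $N_v$ characteristic in $(M_0)_v$, hence normal in $M_v$. Conditions (A1)--(A4) then pass to $M$.
\end{proof}

\subsection*{The tree is computable}

We rely on two algorithms from the literature.

\begin{thm}[\cite{DG13}]\label{thm:DG13}
There is a procedure that takes a finite presentation of a group, a solution to its word problem, and finitely many finite subsets, and halts if and only if the group is hyperbolic relative to the subgroups that they generate. When it halts, it provides presentations of these subgroups.
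\end{thm}

\begin{thm}[\cite{DGr}, see also \cite{Kup}]\label{thm:cusped}
Given presentations of two cusped groups, one can compute one representative of each of the finitely many classes of isomorphisms between them, modulo inner automorphisms.
\end{thm}

Finiteness here is Mostow--Prasad rigidity. The algorithm is the rigid case of \cite{DGr}, which applies because cusped groups are toral relatively hyperbolic and have no abelian splitting relative to their cusps.

\begin{lem}\label{lem:vcusped}
Let $L,L'$ be given by finite presentations, each with a specified cusped subgroup of finite index. One can compute the largest finite normal subgroup of $L'$, and a finite list of isomorphisms $L\to L'$ that contains every isomorphism up to inner automorphisms.
\end{lem}

\begin{proof}
Let $j$ bound the two indices. Let $K_0$ and $K_0'$ be the intersections of all subgroups of index at most $j$ in $L$ and in $L'$. They are cusped, and every isomorphism $L\to L'$ sends $K_0$ onto $K_0'$.

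We can decide whether an automorphism of $K_0'$ is inner, by searching for its representative in the list of Theorem \ref{thm:cusped}. Hence, given $\beta\in\Aut(K_0')$, we can list the elements of $L'$ that induce $\beta$ by conjugation: there is at most one in each coset of $K_0'$. For $\beta=\mathrm{id}$ we obtain the centraliser of $K_0'$, which is the largest finite normal subgroup of $L'$.

Up to an inner automorphism, an isomorphism $\alpha:L\to L'$ restricts to one of the listed isomorphisms $\alpha_0:K_0\to K_0'$. For each generator $x$ of $L$, the element $\alpha(x)$ induces $\alpha_0\ad(x)\alpha_0^{-1}$ on $K_0'$. This leaves finitely many candidates for $\alpha$. We keep those that define homomorphisms, extend $\alpha_0$, and induce bijections $L/K_0\to L'/K_0'$.
\end{proof}

\begin{prop}\label{prop:compute}
Given a finite presentation of an admissible group, one can compute the quotient graph of groups of its admissible tree. One also obtains $k$, a solution to the word problem in each vertex group, and for each block its type, the groups $N_v$ and $R_v$, and the group $K$ in type (K).
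\end{prop}

\begin{proof}
We describe a recursive enumeration of admissible graphs of groups, equipped with these data, in which every one occurs up to isomorphism. It then suffices to apply Tietze transformations to their fundamental groups, in parallel, until the given presentation appears.

We start with the groups of blocks of type (H). Non-elementary hyperbolic groups $H$ can be enumerated together with hyperbolicity constants \cite{Pap}, and so can their actions on $\Z^k$ with finite image. The ordered simplices of a contractible Rips complex give a computable free resolution of $\Z$ over $\Z H$, of finite rank in each degree. So we can enumerate the $2$-cocycles with values in $\Z^k$, and write presentations of the corresponding extensions. All extensions arise in this way.

Cusped groups can be enumerated, since hyperbolicity of a triangulated $3$-manifold is decidable \cite{Kup}. Using coset enumeration, the Reidemeister--Schreier process and Tietze transformations, we enumerate the groups that contain $\Z^{k-1}\times K$ with finite index and with the first factor normal. In the same way we enumerate the groups that are virtually $\Z^{k+1}$.

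All these groups have solvable word problem: we first solve it modulo the free abelian normal subgroup, and then search for the coordinates of an element of that subgroup. We compute $R_v$ by Lemma \ref{lem:vcusped} in type (K). In type (H), a finite normal subgroup of $M_v/N_v$ lies in a ball of computable radius \cite[III.$\Gamma$.3.2]{BH}, so the largest one is found by inspection.

For each block, Theorem \ref{thm:DG13} enumerates the peripheral structures of $M_v/N_v$, with presentations. We keep those whose members have preimages in $M_v$ that are virtually $\Z^{k+1}$. By Remark \ref{rem:relhyp}, these preimages are exactly the allowed families of edge groups. Finally, we enumerate the ways of identifying edge groups with finite index subgroups of the groups of tori. The valence condition in (A1), and (A4), are finite computations in these virtually abelian groups.
\end{proof}

\section{One-ended fibres}\label{sec:fibres}

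This section proves the following.

\begin{thm}\label{thm:exists}
The groups of Theorem \ref{thm:main} are admissible.
\end{thm}

By Corollary \ref{cor:comm} it suffices to consider an extension $1\to G\to M\to Q\to 1$, with $G$ one-ended hyperbolic and $Q\cong\Z^k$. We fix it for the rest of the section.

\subsection*{Refining the JSJ tree}

We use the canonical JSJ tree in its bipartite form.

\begin{thm}[\cite{Bow98, Lev05, GL15}]\label{thm:JSJ}
A one-ended hyperbolic group $G$ acts cocompactly on a bipartite tree $S$, possibly a point, with two-ended edge stabilisers. The action extends to $\Aut(G)$. The vertices of one colour, called \emph{elementary}, have two-ended stabilisers and valence at least $2$, and the stabilisers of any two of them have finite intersection. Each vertex $v$ of the other colour has non-elementary stabiliser, and is of one of two kinds.
\begin{enumerate}
\item \emph{Rigid:} the stabiliser of $v$ in $\Aut(G)$ has finite image in $\Out(G_v)$.
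\item \emph{Hanging:} a finite index subgroup of $G_v$ is the group of a compact orientable hyperbolic surface. Taking stabilisers in this subgroup gives a bijection from the edges at $v$ to the boundary subgroups.
\end{enumerate}
\end{thm}

\begin{thm}[\cite{BLM, Iva}]\label{thm:NT}
Let $\Sigma$ be a compact orientable hyperbolic surface, and let $A$ be a virtually abelian subgroup of its extended mapping class group. There is an $A$-invariant system, possibly empty, of disjoint, pairwise non-isotopic, essential, non-peripheral simple closed curves with the following property. On each complementary piece, the group of mapping classes induced by the stabiliser of that piece is either finite, or has a finite index subgroup generated by a pseudo-Anosov class.
\end{thm}

Here isotopies may move the boundary. The system is the canonical reduction system of a pure abelian normal subgroup of finite index in $A$.

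The group $M$ acts on $S$ through $\Aut(G)$. At a hanging vertex $v$, choose the surface subgroup $F=\pi_1\Sigma$ characteristic in $G_v$. Then $M_v$ normalises $F$ and permutes its boundary subgroups. The group $M_v/F$ is finitely generated and finite-by-abelian, hence virtually abelian, and it maps to the extended mapping class group of $\Sigma$. Take the curves given by Theorem \ref{thm:NT}. The group $M_v$ acts on the tree dual to their lifts. We subdivide each edge of this dual tree, and call the midpoints elementary. We then replace $v$ by the subdivided tree, attaching each edge at $v$ to the piece that contains the corresponding boundary line.

Doing this equivariantly gives a bipartite $M$-tree $S_1$, on which $G$ acts cocompactly with two-ended edge stabilisers. Its elementary vertices have finite valence, at least $2$. At each non-elementary vertex, distinct edges still have $G$-stabilisers with finite intersection. Therefore
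\begin{equation}\label{eq:finite}
G_u\cap G_{u'}\text{ is finite for distinct elementary vertices }u,u'\text{ of }S_1.
\end{equation}

Each non-elementary vertex $w$ of $S_1$ comes with a finite index subgroup $F_w$ of $G_w$ that is normal in $M_w$. It is $G_w$ if $w$ is rigid, and the group of the piece otherwise. We call $w$ \emph{periodic} if the image of $M_w$ in $\Out(F_w)$ is finite, and \emph{pseudo-Anosov} otherwise.

\begin{lem}\label{lem:centres}
One can choose equivariantly, for each non-elementary vertex $w$, a free abelian central subgroup $N_w$ of $M_w$ that injects into $Q$ and satisfies {\rm(A3)} in $S_1$.

If $w$ is periodic, $N_w$ has rank $k$. If $w$ is pseudo-Anosov, $N_w$ has rank $k-1$, and $M_w$ has a finite index subgroup $N_w\times K$, where $K$ is the group of an orientable hyperbolic $3$-manifold of finite volume. In that case $w$ satisfies {\rm(K)}, unless $S_1$ is a point.

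The stabiliser in $M$ of an elementary vertex is virtually $\Z^{k+1}$.
\end{lem}

\begin{proof}
Since $G$ acts cocompactly, the stabiliser in $M$ of any vertex or edge has image of finite index in $Q$. Let $Z$ be the centraliser of $F_w$ in $M_w$. As $F_w$ is non-elementary, $Z\cap G$ is finite. So $Z$ is finitely generated and finite-by-abelian, and it has a characteristic free abelian subgroup $N_w$ of finite index. We choose it for one vertex in each orbit, and conjugate. We have $N_w\cap G=1$. Since $[M_w,N_w]\subset N_w\cap G$, the group $N_w$ is central in $M_w$.

The kernel of $M_w\to\Out(F_w)$ is $F_wZ$, and $M_w/F_w$ is virtually $\Z^k$. This gives the rank of $N_w$ in both cases. An edge $e$ at $w$ is determined by the infinite group $F_w\cap G_e$, so $N_w$ fixes it. If $w$ is periodic, $N_w$ has image of finite index in $Q$, and the rest of (A3) follows from \eqref{eq:finite}.

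If $w$ is pseudo-Anosov, choose $t\in M_w$ inducing an orientation-preserving pseudo-Anosov class, and put $K=F_w\rtimes\langle t\rangle$. By Thurston's theorem \cite{Otal}, $K$ is the group of a hyperbolic $3$-manifold of finite volume. The product $N_w\times K$ has finite index in $M_w$. If $S_1$ is not a point, the piece has boundary, so $K$ is cusped. The edges at $w$ correspond bijectively to the boundary subgroups of $F_w$, hence to the cusp subgroups $C$ of $K$, and their stabilisers in $N_w\times K$ are the groups $N_w\times C$. Distinct cusp subgroups meet trivially, and every $\Z^2$ in $K$ lies in one. This proves (A3) and (K).

Finally, let $e$ join an elementary vertex $u$ to $w$. The group $M_u$ is virtually polycyclic of Hirsch length $k+1$. It contains $\Z^{k+1}$: take the product of $N_w$ with an infinite cyclic subgroup of $F_w\cap G_e$ if $w$ is periodic, and with a cusp subgroup otherwise. So it is virtually $\Z^{k+1}$.
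\end{proof}

\subsection*{Merging periodic vertices}

The tree $S_1$ may fail (A4), as in Example \ref{ex:merge}. We now correct this.

\begin{proof}[Proof of Theorem \ref{thm:exists}]
Suppose first that $S_1$ is a point $w$. Then $M/N_w$ is virtually $G$, or virtually the group of a closed hyperbolic $3$-manifold. In both cases $M$ is admissible, with a single block of type (H). Assume from now on that $S_1$ is not a point.

Call two periodic vertices $w,w'$ equivalent if $N_w$ and $N_{w'}$ are commensurable. Then $N_w\cap N_{w'}\cong\Z^k$ fixes the segment $[w,w']$. By Lemma \ref{lem:centres}, every non-elementary vertex of this segment is periodic and equivalent to $w$. So the edges incident to the vertices of one equivalence class form a subtree. Call these subtrees, and the stars of the pseudo-Anosov vertices, \emph{regions}.

Each edge of $S_1$ lies in exactly one region. Let $T$ be the bipartite graph whose blocks are the regions, whose tori are the elementary vertices lying in at least two regions, and whose edges record incidence. It is a tree, being the skeleton of a transverse covering \cite[Section 4]{Gui}. The group $M$ acts on it, and $G$ acts cocompactly. Condition (A1) follows from Lemma \ref{lem:centres}. Every neighbour of a pseudo-Anosov vertex is a torus, so the same lemma gives (K) and (A3) at the blocks coming from pseudo-Anosov vertices.

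Let $Y$ be the region of a periodic vertex $w$, and let $P$ be its stabiliser in $M$. An element that sends one edge of $Y$ into $Y$ belongs to $P$, so $P$ acts cocompactly on $Y$. Its vertex stabilisers are finitely generated, so $P$ is finitely generated.

Let $p\in P$. The subgroup $N_w\cap p^{-1}N_wp$ has finite index in $N_w$. If $n$ belongs to it, then $n$ and $pnp^{-1}$ lie in $N_w$ and have the same image in $Q$, so they are equal. Applying this to a finite generating set, we find a finite index subgroup $N$ of $N_w$ that is central in $P$. Each edge of $Y$ is fixed by a finite index subgroup of $N$. After shrinking $N$, it fixes one edge in each $P$-orbit, and being central it then fixes $Y$.

The group $G\cap P$ is a vertex group of a splitting of $G$ over two-ended groups, so it is quasiconvex \cite[Proposition 1.2]{Bow98} and hyperbolic. It contains $G_w$, so it is non-elementary. As $N$ injects into $Q$ with image of finite index, $(G\cap P)\times N$ has finite index in $P$. This proves (H). Two distinct edges of $T$ at $Y$ lead to distinct elementary vertices, so \eqref{eq:finite} gives (A3). Condition (A4) holds by the definition of the regions.
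\end{proof}

\section{The case of a single block}\label{sec:block}

\subsection*{Marked isomorphisms}

Let $P$ and $P'$ be groups, with subgroups $E_1,\dots,E_r$ and $E_1',\dots,E_r'$. A \emph{marked isomorphism} is a tuple $(f;p_1,\dots,p_r)$, where $f:P\to P'$ is an isomorphism, $p_i\in P'$, and $f(E_i)=p_iE_i'p_i^{-1}$. Its \emph{boundary maps} are the isomorphisms
\[
\ad(p_i)^{-1}\circ f:E_i\longrightarrow E_i'.
\]
Marked isomorphisms form a groupoid for the law
\begin{equation}\label{eq:compose}
(f;p_i)\,(g;q_i)=(fg;\,f(q_i)p_i),
\end{equation}
under which boundary maps compose. We write $\A(P)$ for the group of marked automorphisms of $P$ whose boundary maps are all the identity. Note that multiplying $p_i$ on the right by an element of $E_i'$ changes the $i$-th boundary map by an arbitrary inner automorphism of $E_i'$.

In this section $P$ and $P'$ are the groups of two blocks of the same type, for the same $k$, as given by Proposition \ref{prop:compute}. The $E_i$ and $E_i'$ are their incident edge groups, and we allow $r=0$. Let $R,R'$ be the largest virtually abelian normal subgroups. We use $N=R^m$ and $N'=(R')^m$, with the same $m$, as in Remark \ref{rem:radical}. Every isomorphism $P\to P'$ sends $N$ onto $N'$. Put
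\[
H=P/N,\qquad H'=P'/N',\qquad \bar E_i=E_i/N,\qquad \bar E_i'=E_i'/N'.
\]
A marked isomorphism $P\to P'$ then has a \emph{reduction}, which is a marked isomorphism $H\to H'$. Our aim is the following.

\begin{prop}\label{prop:list}
One can compute a finite set $\Lambda$ of marked isomorphisms $H\to H'$ with the following property. Every marked isomorphism $P\to P'$ can be replaced by one whose reduction is in $\Lambda$, and whose boundary maps differ from the original ones by inner automorphisms of the $E_i'$.
\end{prop}

We do not claim that all elements of $\Lambda$ lift to $P$.

\subsection*{Lifting automorphisms in type (H)}

Assume in this subsection that the blocks have type (H). Let $\rho:H\to\Aut(N)$ be the action by conjugation, which has finite image. We need two results on hyperbolic groups.

\begin{thm}[Dahmani--Guirardel \cite{DG11}]\label{thm:DG11}
Let $H,H'$ be hyperbolic groups given by finite presentations, with finite tuples of elements $S_1,\dots,S_r$ in $H$ and $S_1',\dots,S_r'$ in $H'$. One can decide whether some isomorphism $H\to H'$ sends each $S_i$ to a conjugate of $S_i'$. One can also compute a finite generating set for the group of automorphisms of $H$ that send each $S_i$ to a conjugate of itself.
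\end{thm}

\begin{thm}[Mineyev \cite{Min}]\label{thm:Min}
If a hyperbolic group $H$ acts by linear isometries on a Banach space $V$, then every class in $H^2(H;V)$ is represented by a bounded cocycle.
\end{thm}

For central extensions, the next lemma is due to Neumann and Reeves \cite{NR}.

\begin{lem}\label{lem:section}
There is a set-theoretic section $s:H\to P$ with the following property. For each word $w$, the element $w(s(h_1),\dots,s(h_n))\in N$ takes only finitely many values as $(h_1,\dots,h_n)$ ranges over the solutions of $w=1$ in $H$.
\end{lem}

\begin{proof}
Give $V=N\otimes\mathbb R$ an $H$-invariant norm. Let $s_0$ be any section, and let $c(g,h)=s_0(g)s_0(h)s_0(gh)^{-1}$ be its cocycle. By Theorem \ref{thm:Min}, there is $b:H\to V$ such that $c-db$ is bounded. Moving the values of $b$ by a bounded amount, we may assume that they lie in the lattice $N$. The section $s(g)=b(g)^{-1}s_0(g)$ has cocycle $c-db$, which is bounded and $N$-valued, so it takes finitely many values.

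If $w(h_1,\dots,h_n)=1$, then $w(s(h_1),\dots,s(h_n))$ is a product of $H$-translates of these values and of their inverses. The number of factors is bounded in terms of the length of $w$. As $\rho(H)$ is finite, the claim follows.
\end{proof}

Let $\A_1\leq\A(H)$ be the group of reductions of those elements $(f;p_i)$ of $\A(P)$ for which $f$ is the identity on $N$.

\begin{lem}\label{lem:index}
The subgroup $\A_1$ has finite index in $\A(H)$.
\end{lem}

\begin{proof}
Fix a finite presentation $\langle x_1,\dots,x_n\mid \mathcal R\rangle$ of $H$. For each $i$, fix a finite set $Y_i\subset E_i$ whose image generates $\bar E_i$. For $y\in Y_i$, let $w_y$ be a word in the $x_j$ that represents the image of $y$.

Given $a=(\alpha;g_i)\in\A(H)$, put $X_j=s(\alpha(x_j))$ and $t_i=s(g_i)$. Define the \emph{signature} of $a$ to be the family consisting of the automorphisms $\rho(\alpha(x_j))$ and $\rho(g_i)$, and of the following elements of $N$:
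\[
w(X_1,\dots,X_n)\quad(w\in\mathcal R),\qquad\quad w_y(X_1,\dots,X_n)\,(t_iyt_i^{-1})^{-1}\quad(y\in Y_i).
\]
The elements of the second family lie in $N$ because $\alpha$ agrees with $\ad(g_i)$ on $\bar E_i$. Each $y$ differs from a value of $s$ by a fixed element of $N$. So Lemma \ref{lem:section} and the finiteness of $\rho(H)$ show that there are only finitely many signatures.

Suppose that $a'=(\alpha';g_i')$ has the same signature as $a$, with corresponding elements $X_j'$ and $t_i'$. The group $P$ has a presentation whose generators are the $X_j$ and a basis of $N$. Its relations say that $N$ is abelian, give the action of each $X_j$ on $N$, and give the values $w(X_1,\dots,X_n)$ for $w\in\mathcal R$. The $X_j'$ yield the same presentation. So there is an automorphism $f$ of $P$ that is the identity on $N$ and sends $X_j$ to $X_j'$. It induces $\alpha'\alpha^{-1}$ on $H$.

Equality of the signatures gives $f(t_iyt_i^{-1})=t_i'y(t_i')^{-1}$ for $y\in Y_i$. The same holds for $y\in N$, since $\rho(g_i)=\rho(g_i')$. It therefore holds on $E_i$. Thus $(f;f(t_i)^{-1}t_i')$ belongs to $\A(P)$, and by \eqref{eq:compose} its reduction is $a'a^{-1}$. Hence $\A_1a=\A_1a'$, and the index of $\A_1$ is at most the number of signatures.
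\end{proof}

The following observation will be used twice.

\begin{rem}\label{rem:linear}
Let $\alpha:P/N\to P'/N'$ be an isomorphism, where $P$ is finitely presented and $N'$ is free abelian of finite rank. For each generator $x$ of $P$, fix a lift $\hat x\in P'$ of $\alpha(xN)$. A homomorphism that induces $\alpha$ has the form $x\mapsto n_x\hat x$, with unknowns $n_x\in N'$. For any word $w$ we have
\[
w\big((n_x\hat x)_x\big)=L_w\big((n_x)_x\big)\cdot w\big((\hat x)_x\big),
\]
where $L_w$ is a linear map with values in $N'$, computed by moving the $n_x$ to the left. So the relators of $P$ give a finite system of linear equations over $\Z$, in general inhomogeneous. Its solutions are the homomorphisms that induce $\alpha$. The matrix of the restriction $N\to N'$ is an affine function of the unknowns.
\end{rem}

\begin{lem}\label{lem:cosets}
One can compute representatives of the left cosets of $\A_1$ in $\A(H)$.
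\end{lem}

\begin{proof}
Theorem \ref{thm:DG11}, applied to generating tuples of the $\bar E_i$, gives generators for the image of $\A(H)$ in $\Aut(H)$. We find the corresponding conjugators by search. The kernel of $\A(H)\to\Aut(H)$ is the product of the centralisers of the $\bar E_i$. By almost malnormality these are the centres of the two-ended groups $\bar E_i$, which we can compute. So we have a finite generating set of $\A(H)$.

Membership in $\A_1$ is decidable. Given $(\alpha;g_i)$, we look for a homomorphism $f$ inducing $\alpha$, and for lifts $p_i$ of the $g_i$, such that $f$ is the identity on $N$ and agrees with $\ad(p_i)$ on the generators of $E_i$. Such an $f$ is automatically bijective. Write $p_i=b_i\hat g_i$, with $\hat g_i$ a fixed lift and $b_i\in N$ unknown. As in Remark \ref{rem:linear}, all the conditions are linear equations.

Starting from the trivial coset, we multiply on the left by the generators and their inverses until no new coset appears. This stops by Lemma \ref{lem:index}.
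\end{proof}

\subsection*{The finite list}

\begin{proof}[Proof of Proposition \ref{prop:list}]
\emph{Type (H).} The isomorphisms between the two-ended groups $\bar E_i$ and $\bar E_i'$ fall into finitely many classes modulo inner automorphisms, and we can compute representatives. Indeed, for suitable $j$ the subgroups $\bar E_i^{\,j}$ and $(\bar E_i')^j$ are infinite cyclic. There are finitely many choices for the maps induced on them and on the finite quotients. For each choice, the isomorphisms modulo conjugation by $(\bar E_i')^j$ form either the empty set or a principal homogeneous space under the finite group $H^1(\bar E_i/\bar E_i^{\,j};\bar E_i^{\,j})$. They are found by Remark \ref{rem:linear}.

For each tuple $\theta=(\theta_1,\dots,\theta_r)$ of representatives, Theorem \ref{thm:DG11} decides whether some marked isomorphism $H\to H'$ has boundary maps $\theta$. If so, we find one by search and call it $a_\theta$. Let $\Lambda$ consist of the products $a_\theta\tau$, where $\tau$ runs over the coset representatives of Lemma \ref{lem:cosets}.

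Let $(f;p_i)$ be a marked isomorphism $P\to P'$. After multiplying each $p_i$ on the right by an element of $E_i'$, the boundary maps of its reduction form one of the tuples $\theta$. The reduction is then $a_\theta\tau a_1$, for some $\tau$ and some $a_1\in\A_1$. Compose $(f;p_i)$ on the right with an element of $\A(P)$ that reduces to $a_1^{-1}$. The boundary maps do not change, and the reduction becomes $a_\theta\tau\in\Lambda$.

\emph{Type (K).} Lemma \ref{lem:vcusped} lists the isomorphisms $\alpha:H\to H'$ up to inner automorphisms. By Remark \ref{rem:relhyp}, the conjugates of the $\bar E_i$ are the commensurators of the subgroups of $H$ isomorphic to $\Z^2$, and likewise in $H'$. So each $\alpha(\bar E_i)$ is conjugate to exactly one $\bar E_j'$, and we find $j$ and a conjugator $g_i$ by search. Let $\Lambda$ consist of the tuples $(\alpha;g_i)$ for which $j=i$ for all $i$.

For $q\in P'$, replacing $(f;p_i)$ by $(\ad(q)f;qp_i)$ preserves the boundary maps. We may therefore assume that $f$ induces a listed $\alpha$. Since $\bar E_i'$ is its own normaliser, the image of $p_i$ lies in $g_i\bar E_i'$. Multiplying $p_i$ on the right by an element of $E_i'$ makes this image equal to $g_i$.
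\end{proof}

\section{Gluing the blocks}\label{sec:glue}

Let $M$ and $M'$ be admissible groups. We compute their graphs of groups by Proposition \ref{prop:compute}. If the two values of $k$ differ, the groups are not isomorphic. So we assume that they agree.

From now on, vertices and edges are those of the finite quotient graphs. We write $M_x$, $M_x'$ for the vertex groups and $E_e$, $E_e'$ for the edge groups, and we regard an edge group as a subgroup of both adjacent vertex groups. For a torus $u$ we put $R_u=M_u$. Fix $m$ so divisible that, for every vertex $x$ of either graph, the group $N_x=R_x^m$ is free abelian and contained in all incident edge groups, and that Remark \ref{rem:radical} applies at all blocks. Any isomorphism between vertex groups respects these subgroups. At a torus, $M_u/N_u$ is finite. We fix a basis of each $N_x$ and each $N_x'$.

\subsection*{Reduction to finitely many frames}

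\begin{lem}\label{lem:BS}
The groups $M$ and $M'$ are isomorphic if and only if there exist
\begin{itemize}
\item an isomorphism $\sigma$ of the quotient graphs that preserves tori, blocks and types, and
\item for each vertex $x$, a marked isomorphism $(f_x;p_{e,x}):M_x\to M'_{\sigma x}$ that matches each incident $E_e$ with $E'_{\sigma e}$,
\end{itemize}
such that for every edge $e$ the two boundary maps $E_e\to E'_{\sigma e}$ coincide.
\end{lem}

\begin{proof}
Such data are an isomorphism of graphs of groups. By Bass--Serre theory \cite{Bass}, they exist if and only if some isomorphism $M\to M'$ admits an equivariant isomorphism of the trees that preserves the kinds of vertices. By Proposition \ref{prop:canonical}, every isomorphism does.
\end{proof}

\begin{defn}
A \emph{frame} consists of a graph isomorphism $\sigma$ as above and, for each vertex $x$, a marked isomorphism
\[
(\alpha_x;g_{e,x}):M_x/N_x\longrightarrow M'_{\sigma x}/N'_{\sigma x}
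\]
that matches the images of $E_e$ and $E'_{\sigma e}$.

A \emph{lift} of the frame consists of homomorphisms $f_x:M_x\to M'_{\sigma x}$ inducing the $\alpha_x$, and of elements $p_{e,x}\in M'_{\sigma x}$ projecting to the $g_{e,x}$, subject to the following condition. For every edge $e$, joining a block $v$ to a torus $u$,
\begin{equation}\label{eq:edge}
\ad(p_{e,v})^{-1}\circ f_v=\ad(p_{e,u})^{-1}\circ f_u\quad\text{on }E_e.
\end{equation}
The lift is \emph{invertible} if all the $f_x$ are bijective.
\end{defn}

Both sides of \eqref{eq:edge} take values in $E'_{\sigma e}$, because this group contains $N'_{\sigma v}$ and $N'_{\sigma u}$. Since edge groups are full preimages of their images, an invertible lift is a family of marked isomorphisms as in Lemma \ref{lem:BS}.

\begin{prop}\label{prop:frames}
One can compute a finite set of frames such that $M\cong M'$ if and only if one of them has an invertible lift.
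\end{prop}

\begin{proof}
Take all graph isomorphisms $\sigma$. At each block, take the marked isomorphisms given by Proposition \ref{prop:list}. At each torus, take all marked isomorphisms between the finite quotients.

Suppose that $M\cong M'$, and consider data as in Lemma \ref{lem:BS}. Apply Proposition \ref{prop:list} at every block. Along an edge $e$, the boundary map on the side of the block changes by an inner automorphism of $E'_{\sigma e}$. We restore the equality of the two boundary maps by multiplying $p_{e,u}$, on the side of the torus, on the right by an element of $E'_{\sigma e}$. The new data are an invertible lift of a listed frame. The converse follows from Lemma \ref{lem:BS}.
\end{proof}

\subsection*{Lifts of a frame: linear algebra}

Fix a frame. Let $d$ be the sum of the ranks of the $N_x$. The \emph{matrix} of a lift is the block diagonal element of $\mathrm{M}_d(\Z)$ formed by the restrictions $f_x:N_x\to N'_{\sigma x}$. Since the $\alpha_x$ are isomorphisms, a lift is invertible if and only if its matrix lies in $\GL_d(\Z)$.

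\begin{lem}\label{lem:linear}
The set $X$ of matrices of lifts is either empty or a coset of an additive subgroup of $\mathrm{M}_d(\Z)$. It is computable.
\end{lem}

\begin{proof}
By Remark \ref{rem:linear}, the homomorphisms $f_x$ are the integer solutions of a linear system. Write $p_{e,x}=b_{e,x}\hat g_{e,x}$, with $\hat g_{e,x}$ a fixed lift and $b_{e,x}\in N'_{\sigma x}$ a further unknown. On a generator of $E_e$, condition \eqref{eq:edge} takes the form
\[
\nu_vc_v=\nu_uc_u.
\]
Here $c_v,c_u\in E'_{\sigma e}$ are computable constants, and $\nu_v\in N'_{\sigma v}$ and $\nu_u\in N'_{\sigma u}$ are computable linear functions of the unknowns.

Put $D=N'_{\sigma v}\cap N'_{\sigma u}$, the intersection being taken in $E'_{\sigma e}$. If $(\nu_v,\nu_u)$ and $(\mu_v,\mu_u)$ both satisfy the displayed equation, then $\mu_v\nu_v^{-1}=\mu_u\nu_u^{-1}$, and this element lies in $D$. Conversely, multiplying both coordinates of a solution by the same element of $D$ gives a solution. So the solutions form the empty set, or a coset of the diagonal copy of $D$ in $N'_{\sigma v}\times N'_{\sigma u}$. As $N'_{\sigma u}$ has finite index in $E'_{\sigma e}$, we can compute $D$. We find a solution, if there is one, by letting $\nu_v$ run over representatives of the finite group $N'_{\sigma v}/D$.

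Thus the lifts are the integer solutions of a computable linear system, and $X$ is the image of this set under an affine map.
\end{proof}

\subsection*{Invertible lifts: an orbit problem}

The \emph{trivial frame} from $M$ to itself has $\sigma=\mathrm{id}$, $\alpha_x=\mathrm{id}$ and $g_{e,x}=1$. Let $Y$ be the set of matrices of its lifts. It contains the identity matrix, and it is computable by Lemma \ref{lem:linear}.

\begin{lem}\label{lem:torsor}
The given frame has an invertible lift if and only if $gY=X$ for some $g\in\GL_d(\Z)$.
\end{lem}

\begin{proof}
If $gY=X$, then $g\in X$, so $g$ is the matrix of an invertible lift.

Conversely, let $f$ be an invertible lift, with matrix $g$. Formula \eqref{eq:compose} makes sense for homomorphisms. It composes boundary maps, so it preserves \eqref{eq:edge}, and it multiplies matrices. Composing $f$ with a lift of the trivial frame gives a lift of the given frame, so $gY\subset X$. Composing $f^{-1}$ with a lift of the given frame gives a lift of the trivial frame, so $g^{-1}X\subset Y$.
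\end{proof}

We use the following case of the orbit algorithm for arithmetic groups.

\begin{thm}[Grunewald--Segal {\cite[Algorithm A]{GS}}]\label{thm:GS}
Given a principal congruence subgroup $\Gamma$ of $\GL_d(\Z)$, a rational linear representation of $\GL_d$ defined over $\mathbb Q$, and two rational vectors in this representation, one can decide whether the vectors lie in the same $\Gamma$-orbit.
\end{thm}

\begin{lem}\label{lem:orbit}
Given cosets $X,Y$ of additive subgroups of $\mathrm{M}_d(\Z)$, one can decide whether $gY=X$ for some $g\in\GL_d(\Z)$.
\end{lem}

\begin{proof}
Let $\GL_d(\Z)$ act on $V=\mathrm{M}_d(\Z)\oplus\Z$ by $g(A,t)=(gA,t)$. Let $\hat X$ and $\hat Y$ be the subgroups generated by $X\times\{1\}$ and $Y\times\{1\}$. The elements of $\hat X$ with last coordinate $1$ are those of $X\times\{1\}$, and likewise for $Y$. So $gY=X$ if and only if $g\hat Y=\hat X$. We may assume that $\hat X$ and $\hat Y$ have the same rank $r$.

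Let $X^{s}$ and $Y^{s}$ be the direct summands of $V$ that contain $\hat X$ and $\hat Y$ with finite index, and let $q$ be a common multiple of the two indices. Then $\hat X=X^{s}\cap(\hat X+qV)$, and likewise for $Y$. Hence $g\hat Y=\hat X$ if and only if
\[
g\hat Y+qV=\hat X+qV\qquad\text{and}\qquad gY^{s}=X^{s}.
\]
The first condition depends only on $g$ modulo $q$. The second says that $g\omega_Y=\pm\omega_X$ in $\bigwedge^rV$, where $\omega_X$ and $\omega_Y$ are the exterior products of bases of $X^s$ and $Y^s$.

Compute coset representatives $g_0$ for the principal congruence subgroup $\Gamma$ of level $q$. For each $g_0$ that satisfies the first condition, Theorem \ref{thm:GS} decides whether $\omega_X$ or $-\omega_X$ lies in the $\Gamma$-orbit of $g_0\omega_Y$.
\end{proof}

\subsection*{The isomorphism problem for admissible groups}

\begin{proof}[Proof of Theorems \ref{thm:adm} and \ref{thm:main}]
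Compute the two graphs of groups, the set $Y$, and the frames of Proposition \ref{prop:frames}. For each frame compute $X$, and discard the frame if $X$ is empty. For each remaining frame, Lemmas \ref{lem:torsor} and \ref{lem:orbit} decide whether it has an invertible lift. The groups are isomorphic exactly when one of the frames has one. This proves Theorem \ref{thm:adm}, and Theorem \ref{thm:main} follows by Theorem \ref{thm:exists}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:others}]
We check that the groups in each class are admissible.

In class (1), choose $m$ such that $A^m$ is torsion-free. The quotient $M/A^m$ maps onto $H$ with finite kernel, so it is non-elementary hyperbolic. Thus $M$ is admissible, with a single block of type (H).

A group in class (2) splits with edge groups $\Z^2$, and each vertex group has infinite cyclic centre, with non-elementary hyperbolic quotient. By the definition in \cite{CK}, distinct edges at a vertex of the Bass--Serre tree have non-commensurable stabilisers, and the centres of two adjacent vertex groups generate a finite index subgroup of the edge group. The first property implies that the centre of a vertex group fixes all incident edges, and gives (A3). The second gives (A4). So the barycentric subdivision of the tree is $1$-admissible.

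A group in class (3) is virtually (closed surface)-by-abelian, so Theorem \ref{thm:exists} applies. The bundles are aspherical, which gives the statement on homotopy equivalence.
\end{proof}

\begin{rem}\label{rem:limits}
Two of the hypotheses deserve a comment.
\begin{itemize}
\item \emph{The finite action in type {\rm(H)}.} It is what makes the number of signatures finite in Lemma \ref{lem:index}. It cannot be dropped from Corollary \ref{cor:others}(1), since the isomorphism problem is undecidable for (free abelian)-by-free groups \cite{Lev08}.
\item \emph{One-endedness of the fibre.} It is used only in Section \ref{sec:fibres}. Without it, a mapping torus need not be admissible. If $\phi$ has finite order in $\Out(G)$, however, then $G\rtimes_\phi\Z$ is virtually $G\times\Z$, and so is admissible for every non-elementary hyperbolic $G$.
\end{itemize}
\end{rem}

\begin{thebibliography}{BLM83}

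\bibitem[Bas93]{Bass} H. Bass, \emph{Covering theory for graphs of groups}, J. Pure Appl. Algebra 89 (1993), 3--47.

\bibitem[BLM83]{BLM} J. Birman, A. Lubotzky and J. McCarthy, \emph{Abelian and solvable subgroups of the mapping class group}, Duke Math. J. 50 (1983), 1107--1120.

\bibitem[Bow98]{Bow98} B. Bowditch, \emph{Cut points and canonical splittings of hyperbolic groups}, Acta Math. 180 (1998), 145--186.

\bibitem[Bow12]{Bow12} B. Bowditch, \emph{Relatively hyperbolic groups}, Internat. J. Algebra Comput. 22 (2012), 1250016.

\bibitem[BH99]{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[CK02]{CK} C. Croke and B. Kleiner, \emph{The geodesic flow of a nonpositively curved graph manifold}, Geom. Funct. Anal. 12 (2002), 479--545.

\bibitem[DGr08]{DGr} F. Dahmani and D. Groves, \emph{The isomorphism problem for toral relatively hyperbolic groups}, Publ. Math. IH\'ES 107 (2008), 211--290.

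\bibitem[DG11]{DG11} F. Dahmani and V. Guirardel, \emph{The isomorphism problem for all hyperbolic groups}, Geom. Funct. Anal. 21 (2011), 223--300.

\bibitem[DG13]{DG13} F. Dahmani and V. Guirardel, \emph{Presenting parabolic subgroups}, Algebr. Geom. Topol. 13 (2013), 3203--3222.

\bibitem[DT19]{DT19} F. Dahmani and N. Touikan, \emph{Deciding isomorphy using Dehn fillings, the splitting case}, Invent. Math. 215 (2019), 81--169.

\bibitem[DT23]{DT23} F. Dahmani and N. Touikan, \emph{Unipotent linear suspensions of free groups}, preprint, 2023.

\bibitem[FLS15]{FLS} R. Frigerio, J.-F. Lafont and A. Sisto, \emph{Rigidity of high dimensional graph manifolds}, Ast\'erisque 372 (2015).

\bibitem[GS80]{GS} F. Grunewald and D. Segal, \emph{Some general algorithms. I: Arithmetic groups}, Ann. of Math. 112 (1980), 531--583.

\bibitem[Gui04]{Gui} V. Guirardel, \emph{Limit groups and groups acting freely on $\mathbb R^n$-trees}, Geom. Topol. 8 (2004), 1427--1470.

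\bibitem[GL11]{GL11} V. Guirardel and G. Levitt, \emph{Trees of cylinders and canonical splittings}, Geom. Topol. 15 (2011), 977--1012.

\bibitem[GL15]{GL15} V. Guirardel and G. Levitt, \emph{Splittings and automorphisms of relatively hyperbolic groups}, Groups Geom. Dyn. 9 (2015), 599--663.

\bibitem[Hem79]{Hem} G. Hemion, \emph{On the classification of homeomorphisms of $2$-manifolds and the classification of $3$-manifolds}, Acta Math. 142 (1979), 123--155.

\bibitem[Iva92]{Iva} N. Ivanov, \emph{Subgroups of Teichm\"uller modular groups}, Transl. Math. Monogr. 115, Amer. Math. Soc., 1992.

\bibitem[JKS26]{JKS} A. Jaikin-Zapirain, M. Kudlinska and P. S\'anchez-Peralta, \emph{Thurston norm, polytopes and splitting complexity}, arXiv:2606.31774.

\bibitem[Kup19]{Kup} G. Kuperberg, \emph{Algorithmic homeomorphism of $3$-manifolds as a corollary of geometrization}, Pacific J. Math. 301 (2019), 189--241.

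\bibitem[Lev05]{Lev05} G. Levitt, \emph{Automorphisms of hyperbolic groups and graphs of groups}, Geom. Dedicata 114 (2005), 49--70.

\bibitem[Lev08]{Lev08} G. Levitt, \emph{Unsolvability of the isomorphism problem for [free abelian]-by-free groups}, preprint, 2008.

\bibitem[MN24]{MN} A. Margolis and H. T. Nguyen, \emph{Quasi-isometric rigidity of extended admissible groups}, preprint, 2024.

\bibitem[Mar26]{Mar} A. Martino, \emph{The conjugacy problem in cyclic extensions of one-ended hyperbolic groups}, arXiv:2608.08595.

\bibitem[Min01]{Min} I. Mineyev, \emph{Straightening and bounded cohomology of hyperbolic groups}, Geom. Funct. Anal. 11 (2001), 807--839.

\bibitem[NR97]{NR} W. Neumann and L. Reeves, \emph{Central extensions of word hyperbolic groups}, Ann. of Math. 145 (1997), 183--192.

\bibitem[Ota96]{Otal} J.-P. Otal, \emph{Le th\'eor\`eme d'hyperbolisation pour les vari\'et\'es fibr\'ees de dimension $3$}, Ast\'erisque 235 (1996).

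\bibitem[Pap96]{Pap} P. Papasoglu, \emph{An algorithm detecting hyperbolic groups}, in: Geometric and computational perspectives on infinite groups, DIMACS Ser. 25, Amer. Math. Soc., 1996, 193--200.

\bibitem[Sel95]{Sela} Z. Sela, \emph{The isomorphism problem for hyperbolic groups. I}, Ann. of Math. 141 (1995), 217--283.

\end{thebibliography}

\end{document}
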